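\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}

\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newenvironment{proof}[1][Proof]{\medskip\noindent{\bf #1.}}{\hfill\rule{.5em}{1em}\medskip}

\def\RR{{\mathbb R}}
\def\CP{{\mathbb C\mathbb P}}
\def\E{{\mathcal E}}
\def\Rm{{\mathcal R}}

\begin{document}

\title{Singular Metrics, Scalar Curvature,\\ and Symplectic $4$-Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Can a compact manifold with no metric of positive scalar curvature acquire one if the metric is only required to be uniformly Euclidean along a set of codimension three? Schoen conjectured that it cannot, and that any such metric of non-negative scalar curvature is in fact smooth and Ricci-flat. We prove this conjecture for every symplectic $4$-manifold, and hence for every complex surface of K\"ahler type.
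\end{abstract}

\bigskip

By a {\em singular metric} on a smooth compact manifold $M$ we mean a smooth Riemannian metric $g$ on $M\setminus S$, where $S$ is a finite disjoint union of closed submanifolds of codimension at least $3$, such that
$$\Lambda^{-1}g_0\leq g\leq \Lambda g_0$$
for some constant $\Lambda$ and some smooth metric $g_0$ on $M$. Such metrics are also called $L^\infty$, or uniformly Euclidean. Nothing is assumed about the derivatives of $g$ near $S$, and all curvature conditions refer to $M\setminus S$. We say that the singularities are {\em removable} if $g$ extends to a smooth metric for some smooth structure on $M$ that agrees with the given one on $M\setminus S$. (New coordinates must be allowed, since a smooth metric can be pulled back by a bi-Lipschitz homeomorphism that is only smooth off $S$.) The basic problem about the scalar curvature $s$ of these metrics was posed by Schoen; see \cite[Conjecture 1.5]{LM}.

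\medskip
\noindent{\bf Conjecture (Schoen).} {\em If $M$ has no smooth metric with $s>0$, then every singular metric on $M$ with $s\geq 0$ is Ricci-flat, and its singularities are removable.}
\medskip

Li and Mantoulidis \cite{LM} proved this in dimension $3$, while Cecchini, Frenck and Zeidler \cite{CFZ} found simply connected counter-examples in dimensions $\geq 8$. In dimension $4$, Kazaras \cite{Kaz} ruled out singular metrics of positive scalar curvature on {\em enlargeable} manifolds, and Dai, Wang, Wang and Wei \cite{DWWW} obtained the full conclusion for isolated singularities on connected sums with a torus. These four-dimensional results depend on a large fundamental group. They say nothing about a $K3$ surface, or about a simply connected surface of general type. Here we prove the conjecture for all $4$-manifolds that carry a symplectic form.

\begin{main}\label{A}
Let $M$ be a compact symplectic $4$-manifold, and let $g$ be a singular metric on $M$ with $s\geq 0$. Then either $M$ is rational or ruled, or else the singularities of $g$ are removable, and the resulting Riemannian manifold is a $K3$, Enriques, Abelian or hyper-elliptic surface with a Ricci-flat K\"ahler metric.
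\end{main}

No relation between $g$ and the symplectic form is assumed. We call $M$ {\em rational or ruled} if it is diffeomorphic to $\CP_2$ or to an $S^2$-bundle over a surface, blown up at $k\geq 0$ points. All of these have smooth metrics with $s>0$, so Theorem \ref{A} does contain the symplectic case of the conjecture. For smooth metrics, the fact that no other symplectic $4$-manifold admits $s>0$ is due to Taubes \cite{T1}, Liu \cite{Liu} and Ohta--Ono \cite{OO}.

There is also a quantitative version. We write $s_-=\max(-s,0)$.

\begin{main}\label{B}
Let $M$ be a compact symplectic $4$-manifold which is not rational or ruled, and let $X$ be its minimal model. Then every singular metric on $M$ whose scalar curvature is bounded below satisfies
$$\int_{M\setminus S}s_-^2\,d\mu\geq 32\pi^2c_1^2(X).$$
If equality holds, the metric is Einstein and its singularities are removable.
\end{main}

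For a complex surface of general type, LeBrun \cite{L96} showed that the right-hand side is the infimum of $\int s^2d\mu$ over smooth metrics. Thus the constant is sharp, and singular metrics cannot improve on the Yamabe invariant. Shi and Tam \cite{ST} proved results of this kind on general manifolds, but for metrics which are continuous and have some Sobolev regularity across $S$.

When $b_+\geq 2$, the symplectic form is not needed for the conjecture itself:

\begin{main}\label{C}
Schoen's conjecture holds for every compact oriented $4$-manifold with $b_+\geq 2$ and a non-zero Seiberg--Witten invariant.
\end{main}

Our plan comes from LeBrun's classification \cite{L09} of the symplectic $4$-manifolds that admit Einstein metrics with $\lambda\geq 0$. There, two constraints are played against each other. The theorems of Taubes and Liu show that $s\geq 0$ forces $c_1^2\leq 0$ unless $M$ is rational. The Hitchin--Thorpe inequality forces $c_1^2\geq 0$, and its equality case identifies the metric. Neither constraint applies directly to a singular metric. The second will become available through the following result.

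\begin{thm}\label{remove}
If a singular metric on a compact oriented $4$-manifold is Einstein, then its singularities are removable.
\end{thm}

The idea of approaching such a statement through synthetic Ricci bounds is taken from \cite{DWWW}. To recover the first constraint, we cut out $S$ along a stable minimal hypersurface, as in \cite{LM,Kaz}. In those papers the hole is then filled with positive scalar curvature. In dimension $4$ this changes the manifold in a way that preserves enlargeability, but gives no evident control of Seiberg--Witten invariants. We instead put the original piece back, with an arbitrary metric, at the end of a long neck. The relevant Seiberg--Witten estimate weights the scalar curvature by the length of a self-dual harmonic form, and this form decays exponentially along the neck. Hypersurfaces of positive scalar curvature were earlier combined with Seiberg--Witten theory by Chodosh, M\'aximo and Mukherjee \cite{CMM}, in their study of complete metrics with $s\geq 1$.

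We now fix some conventions. From here on, $M$ is a compact connected oriented $4$-manifold, and $\Delta=d^*d$. The scalar curvature of $\hat g=u^2g$ satisfies
\begin{equation}\label{conf}
u^2\hat s=s+6\frac{\Delta u}{u},\qquad
\int\hat s_-^2\,d\hat\mu=\int\Big(s+6\frac{\Delta u}{u}\Big)_-^2\,d\mu .
\end{equation}
On a smooth compact Riemannian $4$-manifold $(N,g)$, possibly with boundary, we set
$$\E_N(v)=\int_N(6|\nabla v|^2+sv^2)\,d\mu,\qquad
Q(N,g)=\inf_{0\neq v\in H^1(N)}\frac{\E_N(v)}{\|v\|_{L^4}^2}.$$
Here $H^1(N)$ is the Sobolev space, with no boundary condition. Finally, we call $M$ {\em admissible, with constant $y\geq 0$}, in either of two cases:
\begin{description}
\item{(a)} $M$ is as in Theorem \ref{B}, and $y=4\pi\sqrt{2c_1^2(X)}$; or
\item{(b)} $M$ is as in Theorem \ref{C}, and $y=0$.
\end{description}
Case (a) makes sense because $c_1^2(X)\geq 0$, by \cite{T2} if $b_+\geq 2$ and by \cite[Theorem A]{Liu} if $b_+=1$.

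Gauge theory enters only through the next lemma. It is a conformally invariant form of an estimate of LeBrun \cite{L97}. We include the proof because we need to know the test function, and not just the resulting bound on $Q$.

\begin{lem}\label{sw}
If $M$ is admissible, then every smooth metric on $M$ has a self-dual harmonic $2$-form $\omega$ with $\int|\omega|^2d\mu=1$ such that $|\omega|^{1/2}\in H^1(M)$ and
$$\E_M(|\omega|^{1/2})\leq -y.$$
\end{lem}

\begin{proof}
Given a spin$^c$ structure with first Chern class $c$, consider the equations
\begin{equation}\label{pert}
D_A\Phi=0,\qquad -iF_A^+=\sigma(\Phi)-t\omega,
\end{equation}
where $\sigma$ is the usual quadratic map, with $|\sigma(\Phi)|^2=|\Phi|^4/8$. We first choose $\omega$, of unit $L^2$ norm, and the spin$^c$ structure so that
\begin{equation}\label{choice}
4\pi\sqrt2\;c\cdot[\omega]\leq -y,
\end{equation}
and so that, for each metric in the given conformal class, (\ref{pert}) has a solution for all large $t$.

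In case (b), take a spin$^c$ structure with non-zero invariant and any $\omega$, and reverse the sign of $\omega$ if necessary.

In case (a), write $M=X\#k\overline{\CP}_2$. Let $K$ be the canonical class of $X$, and let $E_1,\dots,E_k$ be the exceptional classes. We claim that $\omega$ can be chosen with $K\cdot[\omega]\geq\sqrt{K^2}$. If $b_+\geq2$, we normalize the self-dual part of the harmonic representative of $K$; should this part vanish, then $K^2=0$ and any $\omega$ will do. If $b_+=1$, we take $[\omega]$ in the component of the positive cone that contains the symplectic class. By \cite[Theorems A and B]{Liu}, $K$ lies in the closure of this component, and the claim is the reverse Cauchy--Schwarz inequality.

By Taubes \cite{T1}, the canonical spin$^c$ structure of $M$ has invariant $\pm1$. When $b_+=1$, this refers to the chamber containing (\ref{pert}) for large $t$. Reflection in each $E_j$ is induced by a diffeomorphism, which preserves the components of the positive cone when $b_+=1$. The same conclusion therefore holds for spin$^c$ structures with $c=-K\pm E_1\pm\dots\pm E_k$. Choosing the signs so that each $\pm E_j\cdot[\omega]\leq0$ gives (\ref{choice}).

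Now let $(A,\Phi)$ solve (\ref{pert}), and put $\theta=-iF_A$, so that $[\theta]=-2\pi c$ and $|\Phi|^2=2\sqrt2\,|\theta^++t\omega|$. The Weitzenb\"ock formula gives
\begin{align*}
0&=\int\big(4|\nabla\Phi|^2+s|\Phi|^2+8\langle\theta^+,\sigma(\Phi)\rangle\big)\,d\mu\\
&\geq\int\big(2\sqrt2\,ts|\omega|-2\sqrt2\,|s||\theta^+|+8|\theta^+|^2+8t\langle\theta^+,\omega\rangle\big)\,d\mu\\
&\geq t\Big(2\sqrt2\int s|\omega|\,d\mu-16\pi\,c\cdot[\omega]\Big)-\frac14\int s^2d\mu .
\end{align*}
Letting $t\to\infty$, we find that $\int s|\omega|\,d\mu\leq-y$. The same argument applies to $u^2g$ for any smooth $u>0$, and yields
$$\int\Big(6\big\langle\nabla u,\nabla(|\omega|/u)\big\rangle+s|\omega|\Big)d\mu\leq-y.$$
Take $u=(w^2+\eta^2)^{1/4}$, where $w=|\omega|$ and $\eta>0$. As functions of $w$,
$$0\leq\frac{du}{dw}=\frac{w}{2u^3}\leq\frac1{2u}\leq\frac1u-\frac{w^2}{2u^5}=\frac{d}{dw}\Big(\frac wu\Big).$$
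Hence $\int(6|\nabla u|^2+s|\omega|)\,d\mu\leq-y$. The lemma follows by weak lower semi-continuity as $\eta\to0$.
\end{proof}

The next lemma is the central step. It says that a cohomologically trivial piece of $M$ can be ignored, provided it lies behind a suitable hypersurface.

\begin{lem}\label{neck}
Let $M$ be admissible, and write $M=N\cup B$, where $N$ and $B$ are smooth compact domains meeting along their common boundary $Y$. Suppose that the restriction map $H^2(M,\RR)\to H^2(B,\RR)$ is zero. Let $g$ be a smooth metric on $N$ for which $Y$ is minimal and the operator $6\Delta_Y+s_Y$ is positive definite. Then $Q(N,g)\leq-y$.
\end{lem}

\begin{proof}
Suppose that $Q(N,g)>-y$. We first make $g$ a product near $Y$. In Fermi coordinates, $g=dt^2+h_t$ for small $t\leq0$. Fix a smooth function $\psi\leq 0$ on $(-\infty,0]$ with $\psi(x)=x$ for $x\leq-1$ and $\psi=0$ near $0$. Set $\varphi(t)=\delta\psi(t/\delta)$ and $g_\delta=dt^2+h_{\varphi(t)}$. On the collar $-\delta\leq t\leq0$, the scalar curvature of $g_\delta$ is
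$$-\varphi''(t)\,\big({\rm tr}_{h}\dot h\big)\big|_{\varphi(t)}+O(1).$$
This is bounded independently of $\delta$, since $\varphi''=O(\delta^{-1})$, while the trace is $O(\delta)$ by minimality. Thus $g_\delta\to g$ in $C^0$, and the scalar curvatures converge in $L^2$. Because $\int 6|\nabla v|^2\leq\E_N(v)+C\|v\|^2_{L^4}$, it follows that $\liminf_{\delta\to 0}Q(N,g_\delta)\geq Q(N,g)$. The metric on $Y$ is unchanged, so we may assume that $g$ is a product near $Y$.

Choose any metric on $B$ which is a product near $Y$ and induces $h_0$ there. For a positive integer $T$, we then have a smooth metric on
$$M\cong B\cup\big(Y\times[0,T]\big)\cup N.$$
Let $\omega$ be the form provided by Lemma \ref{sw} for this metric, and put
$$B_t=B\cup\big(Y\times[0,t]\big),\qquad e(t)=\int_{B_t}|\omega|^2d\mu=\int_{B_t}\omega\wedge\omega.$$
By hypothesis $\omega=d\alpha$ on $B_t$, so $e(t)=\int_{Y\times\{t\}}\alpha\wedge\omega$. Since $\omega$ is exact on $Y\times\{t\}$, this integral does not change if $\alpha$ is replaced by any other primitive on $Y\times\{t\}$. Hodge theory on $Y$ supplies a primitive whose $L^2$ norm is at most $C\|\omega\|_{L^2(Y\times\{t\})}$, with $C$ depending only on $(Y,h_0)$. Therefore $e(t)\leq Ce'(t)$, and so
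\begin{equation}\label{decay}
\int_B|\omega|^2d\mu=e(0)\leq \exp(-T/C).
\end{equation}

Since $6\Delta_Y+s_Y$ is positive definite, $\E$ is coercive on $H^1(Y\times[0,1])$. The number $Q_0=Q(Y\times[0,1])$ is therefore positive, and $q=\min(Q(N,g),Q_0)$ satisfies $q>-y$. Let $v=|\omega|^{1/2}$, and sum over $N$ and the $T$ unit segments of the neck. This gives
$$\E_{M\setminus B}(v)\geq q\,\|v\|^2_{L^4(M\setminus B)}=q\,(1-e(0))^{1/2}.$$
Indeed, if $q\geq0$ we use $\sum a_j\geq(\sum a_j^2)^{1/2}$ for $a_j\geq 0$, and if $q<0$ we simply discard the segments. On the other hand, the metric on $B$ is independent of $T$, so
$$\E_B(v)\geq-\|s\|_{L^2(B)}\,e(0)^{1/2}.$$
By (\ref{decay}), we get $\E_M(v)>-y$ for large $T$, contradicting Lemma \ref{sw}.
\end{proof}

We now return to singular metrics. Enlarging $S$ does no harm, so we pass a small circle through each of its isolated points, and assume henceforth that $S$ is a non-empty disjoint union of circles. We take $g_0$ to be a flat product on a tube $S^1\times B^3$ around each circle, and write $\rho$ for the $g_0$-distance to $S$. The Laplacian of $g$ is a uniformly elliptic operator on $M$, in divergence form, with bounded measurable coefficients. We need two consequences of this.
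\begin{itemize}
\item If $f$ is bounded and has mean zero, then $\Delta\phi=f$ has a weak solution with $\|\phi\|_{L^\infty}\leq C\|f\|_{L^3}$. It is smooth wherever $f$ and $g$ are \cite[Chapter 8]{GT}.
\item If $U=\{\rho<a\}$ and $a$ is small, there is a smooth function $G\geq0$ on $M\setminus S$, with $\Delta G$ bounded, such that
\begin{equation}\label{green}
\Delta G=0\quad\mbox{and}\quad C^{-1}\rho^{-1}\leq G\leq C\rho^{-1}\qquad\mbox{on }U\setminus S.
\end{equation}
\end{itemize}
For the second statement, recall that the Dirichlet Green's function of each tube of radius $3a$ is comparable to ${\rm dist}^{-2}$ on compact subsets \cite{LSW}. We integrate it along the core circle, and multiply by a cut-off function equal to $1$ on $U$.

The hypersurface required by Lemma \ref{neck} is produced by the method of \cite{LM,Kaz}.

\begin{lem}\label{cut}
Let $g$ be a singular metric with $s>0$ near $S$, and let $\eta>0$. Then there are a decomposition $M=N\cup B$, with $N\cap S=\emptyset$, and a smooth function $u\geq1$ on $N$ with $|\Delta u|\leq\eta$, such that $B$ and the metric $u^2g$ on $N$ have the properties required in Lemma \ref{neck}.
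\end{lem}

\begin{proof}
Choose $U=\{\rho<a\}$ so that $s>0$ on $U\setminus S$. Let $u=1+\varepsilon G$ and $\hat g=u^2g$. For small $\varepsilon$ we have $|\Delta u|\leq\eta$. On $U\setminus S$, the metric $\hat g$ has $\hat s>0$ and is comparable to $(1+\varepsilon/\rho)^2g_0$. Here and below, constants are independent of $\varepsilon$ and of the parameter $b\in(0,\varepsilon)$, which will be chosen last.

We work in one tube at a time. Let $\Omega$ minimize $\hat g$-perimeter among all sets with
$$\{\rho<b\}\subset\Omega\subset\{\rho<a/2\}.$$
As usual, we normalize $\Omega$ so that $\partial\Omega$ is the support of its perimeter measure. We have three estimates on $\hat g$-areas.
\begin{description}
\item{(i)} The area of $\partial\Omega$ is at most $C_1\varepsilon^2$. This follows by comparison with $\{\rho<\varepsilon\}$.
\item{(ii)} If $\partial\Omega$ meets $\{\rho=t\}$, where $2b\leq t\leq a/4$, then its area in $\{t/2<\rho<3t/2\}$ is at least $c(t+\varepsilon)^3$. This is the density estimate for perimeter minimizers \cite{Mag}, in a $g_0$-ball of radius $t/2$. On that ball, $\hat g$ is uniformly comparable to a constant multiple of $g_0$. The proof of the estimate only compares $\Omega$ with its union and difference with concentric balls and applies isoperimetric inequalities, so $c$ depends only on the comparison constant.
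\item{(iii)} If $\partial\Omega$ separates $\{\rho=t_1\}$ from $\{\rho=t_2\}$, then its area is at least
$$c\min_{t_1\leq t\leq t_2}t^2(1+\varepsilon/t)^3.$$
This follows by projecting radially onto $S^1\times S^2$.
\end{description}

For small $\varepsilon$, (i) and (ii) show that $\partial\Omega$ misses the connected hypersurface $\{\rho=a/4\}$. By (i) and (iii), this hypersurface lies outside $\Omega$. Since $\Omega$ is a minimizer, its closure is therefore contained in $\{\rho<a/4\}$.

Fix such an $\varepsilon$, and choose $t_0<\varepsilon$ with $c\varepsilon^3/t_0>C_1\varepsilon^2$. By (i) and (ii), $\partial\Omega$ meets at most $C_1/(c\varepsilon)$ of the levels $\{\rho=4^{-j}t_0\}$ with $j\geq 0$ and $4^{-j}t_0\geq2b$. If $b$ is small enough, it thus misses one such level $\{\rho=t\}$. By (i), (iii) and the choice of $t_0$, this level lies inside $\Omega$. Since $\Omega$ is a minimizer, it therefore contains a neighborhood of $\{\rho\leq t\}$.

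Thus $\partial\Omega$ touches neither obstacle, and so is a smooth, two-sided, stable minimal hypersurface. Let $B$ be the union of the sets $\overline\Omega$ over all the tubes, and let $Y=\partial B$. The stability inequality and the Gauss equation give
$$\int_Y\big(2|\nabla\phi|^2+s_Y\phi^2\big)\geq\int_Y\hat s\,\phi^2$$
for all $\phi$, with respect to the metric induced by $\hat g$. Hence $6\Delta_Y+s_Y$ is positive definite. Finally, $B\subset U$ and $H^2(U,\RR)=0$.
\end{proof}

We can now prove the inequalities.

\begin{lem}\label{ineq}
Let $M$ be admissible. Then no singular metric on $M$ has $\inf s>0$, and every singular metric with $\inf s>-\infty$ satisfies $\|s_-\|_{L^2}\geq y$.
\end{lem}

\begin{proof}
If $\inf s>0$, apply Lemma \ref{cut} with $6\eta<\inf s$. By (\ref{conf}), $u^2g$ has positive scalar curvature on $N$. Thus $Q(N,u^2g)>0$, contradicting Lemma \ref{neck}.

Next, suppose only that $s>0$ near $S$. Lemmas \ref{neck} and \ref{cut}, the Cauchy--Schwarz inequality and (\ref{conf}) then give
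$$-y\geq Q(N,u^2g)\geq-\|s_-\|_{L^2}-6\eta\,{\rm Vol}(M,g)^{1/2},$$
and we let $\eta\to0$.

Finally, suppose that $s\geq-L$ for some $L\geq0$. Let $\chi_\delta:M\to[0,1]$ be a smooth function which equals $1$ near $S$ and is supported in $\{\rho<\delta\}$, and let $\bar\chi_\delta$ be its mean. We can solve
$$6\Delta w_\delta=(L+1)(\chi_\delta-\bar\chi_\delta)$$
with $w_\delta\to1$ uniformly as $\delta\to0$. For small $\delta$, the function $s+6\Delta w_\delta/w_\delta$ is positive near $S$, and is everywhere at least $s-o(1)$. The previous case therefore applies to the singular metric $w_\delta^2g$, and gives $y\leq\|s_-\|_{L^2}+o(1)$.
\end{proof}

The borderline cases are handled by the usual deformation arguments.

\begin{lem}\label{einstein}
Let $g$ be a singular metric on an admissible manifold. If $s\geq0$, then $g$ is Ricci-flat. If $s$ is bounded below and $\|s_-\|_{L^2}=y>0$, then $g$ is Einstein.
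\end{lem}

\begin{proof}
Suppose that $s\geq0$ and $s\not\equiv0$. Choose a non-zero $f\in C_c^\infty(M\setminus S)$ with $0\leq f\leq s$, and solve $6\Delta\phi=\bar f-f$, where $\bar f>0$ is the mean of $f$. For small $\tau>0$, the function $w=1+\tau\phi$ satisfies $6\Delta w+sw\geq\tau\bar f$. Thus $w^2g$ has $\inf s>0$, contradicting Lemma \ref{ineq}.

Hence $s\equiv0$. If the Ricci tensor $r$ is not identically zero, choose $\chi\geq0$ in $C_c^\infty(M\setminus S)$ with $\chi r\not\equiv0$, and let $g_\tau=g-\tau\chi r$. The derivative $f$ of the scalar curvature at $\tau=0$ has compact support in $M\setminus S$, and $\int f=\int\chi|r|^2>0$. Define $\phi$ and $w$ from $f$ as before. Then
$$6\Delta_{g_\tau}w+s_{g_\tau}w=\tau\bar f+O(\tau^2).$$
The error is uniform, because it is supported in ${\rm supp}\,\chi$. This again contradicts Lemma \ref{ineq}, so $g$ is Ricci-flat.

Now suppose that $s$ is bounded below and $\|s_-\|_{L^2}=y>0$. By Lemma \ref{ineq}, $g$ minimizes $\int s_-^2d\mu$ under variations compactly supported in $M\setminus S$. By (\ref{conf}), conformal variations show that $s_-$ is harmonic on $M\setminus S$. It follows that
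$$\int\chi^2|\nabla s_-|^2\leq4\int s_-^2|\nabla\chi|^2\qquad\mbox{for all }\chi\in C_c^\infty(M\setminus S).$$
Since $s_-$ is bounded and $S$ has zero capacity, $s_-$ is constant. Thus $s$ is a negative constant. The first variation of $\int s^2d\mu$ is then $-2s$ times the trace-free Ricci tensor, which must therefore vanish.
\end{proof}

It remains to remove the singularities. We use the following version of a truncation argument of Serrin \cite{Ser}.

\begin{lem}\label{sub}
Let $g$ be a singular metric, and let $O\subset M$ be open. Let $f\geq1$ be smooth on $O\setminus S$, and suppose that $\Delta f\leq Vf$ there, where $V\geq0$ is continuous and $\rho^2V\to0$ as $\rho\to0$. If $f\in L^p_{loc}(O)$ for some $p>3$, then $f\in L^m_{loc}(O)$ for every $m<\infty$. If moreover $V\in L^3_{loc}(O)$, then $f$ is a weak $H^1_{loc}$ subsolution on all of $O$, and is locally bounded.
\end{lem}

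\begin{proof}
Choose $\beta\in(0,1]$ with $3(1+\beta)\leq p$. Given $\gamma\geq1$ and $k\geq1$, set
$$F=\min\big(f^\gamma,\;k^\gamma(f/k)^{(1+\beta)/2}\big).$$
As a function of $f$, the quantity $F^2/f$ has derivative at least $\beta F^2/f^2$; moreover, $|\nabla F|\leq\gamma F|\nabla\log f|$. Testing the inequality against $\chi^2F^2/f$, where $\chi\in C_c^\infty(O\setminus S)$, therefore gives
$$\int|\nabla(\chi F)|^2\leq C(\beta,\gamma)\int\big(|\nabla\chi|^2+V\chi^2\big)F^2.$$
Since $S$ has codimension $3$, we have Hardy's inequality $\int\rho^{-2}\phi^2\leq C\|\phi\|_{H^1}^2$. Because $\rho^2V\to0$, the term involving $V$ can be absorbed. For $\chi$ supported in a fixed compact subset of $O$, we obtain
$$\int|\nabla(\chi F)|^2\leq C\int\big(|\nabla\chi|^2+\chi^2\big)F^2,$$
with $C$ independent of $k$.

Now take $\chi=\zeta\chi_j$, where $\zeta\in C_c^\infty(O)$, and where the $\chi_j\to1$ are logarithmic cut-off functions that vanish near $S$ and satisfy $\|\nabla\chi_j\|_{L^3}\to0$. For fixed $k$ we have $F^2\in L^3_{loc}$, so $\int\zeta^2|\nabla\chi_j|^2F^2\to0$. We let $j\to\infty$, and then $k\to\infty$. This shows that $f\in L^{2\gamma}_{loc}$ implies $f^\gamma\in H^1_{loc}\subset L^4_{loc}$. Starting from $\gamma=1$ and iterating, we get $f\in H^1_{loc}\cap L^m_{loc}$ for all $m<\infty$.

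If $V\in L^3_{loc}$, the same cut-offs show that $\Delta f\leq Vf$ holds weakly across $S$. Moser's local maximum estimate then applies.
\end{proof}

As in \cite{BKN}, the subsolutions will come from refined Kato inequalities. Suppose that a tensor field $T$ satisfies
\begin{equation}\label{kato}
\langle\nabla^*\nabla T,T\rangle\leq V(1+|T|^2),\qquad
\big|\nabla|T|\big|^2\leq\kappa|\nabla T|^2+V(1+|T|^2),
\end{equation}
where $\frac12<\kappa<1$. Then $P=(1+|T|^2)^{1/2}$ obeys $P\Delta P\leq CVP^2-(\kappa^{-1}-1)|\nabla P|^2$, and hence
\begin{equation}\label{power}
f=P^{2-1/\kappa}\qquad\mbox{satisfies}\qquad\Delta f\leq CVf.
\end{equation}

We also need the following fact about maps.
\begin{description}
\item{($*$)} Let $u$ be a continuous map from a ball in $\RR^4$ to $\RR^4$. If $u$ is locally bi-Lipschitz, with a uniform constant, on the complement of a line $\ell$, then $u$ is everywhere a locally bi-Lipschitz homeomorphism.
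\end{description}
Indeed, $u$ is Lipschitz, and its Jacobian is bounded away from zero and has one sign, since the complement of $\ell$ is connected. Up to a reflection, $u$ is therefore quasiregular. If the branch set of a non-constant quasiregular map in dimension $4$ is non-empty, its image has positive $2$-dimensional Hausdorff measure \cite[\S III.5]{Ric}. Here that image lies in the rectifiable curve $u(\ell)$, so there is no branching. The local inverses are Lipschitz because generic segments miss $u(\ell)$.

\begin{proof}[Proof of Theorem \ref{remove}]
Let $r=\lambda g$, and let $\Rm$ denote the curvature tensor. The length metric $d$ of $(M\setminus S,g)$ is bi-Lipschitz to the distance of $g_0$, so its completion is $M$. The volume measure $\mu$ is the $4$-dimensional Hausdorff measure of $d$.

\smallskip
{\em Step 1: $(M,d,\mu)$ is an ${\rm RCD}(\lambda,4)$ space.} We use Honda's criterion \cite{Hon}. It concerns compact spaces that are smooth with $r\geq\lambda g$ off a closed null set $S$, and that have cut-off functions $\phi_k\in C_c^\infty(M\setminus S,[0,1])$, eventually equal to $1$ on each compact subset, with $\sup_k\|\Delta\phi_k\|_{L^1}<\infty$. Such a space is ${\rm RCD}(\lambda,4)$ provided that
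\begin{itemize}
\item the inclusion $H^1\subset L^2$ is compact;
\item $H^1$ functions with $|\nabla u|\leq1$ have $1$-Lipschitz representatives; and
\item the eigenfunctions of $\Delta$ are Lipschitz.
\end{itemize}

For the cut-offs, take $\phi_k=\zeta(G/k)$, where $\zeta=1$ on $[0,1]$ and $\zeta=0$ on $[2,\infty)$. By (\ref{green}), $G$ has the same flux through all of its high level sets. The coarea formula thus gives $\int_{\{k\leq G\leq2k\}}|\nabla G|^2=Ck$, and so $\|\Delta\phi_k\|_{L^1}=O(1/k)$. The first two listed conditions are immediate from the definitions of $g$ and $d$.

Now let $u$ be an eigenfunction. It is bounded, and Meyers' theorem \cite{Mey} gives $\nabla u\in L^{2+\epsilon}$ for some $\epsilon>0$. Separating the trace from the Hessian shows that
$$\big|\nabla|\nabla u|\big|\leq\sqrt{3/4}\;|\nabla^2u|+\tfrac14|\Delta u|.$$
Together with Bochner's formula, this shows that $T=du$ satisfies (\ref{kato}) for any $\kappa\in(\frac34,1)$, with $V$ constant. As $\kappa\to\frac34$, the exponent $2-1/\kappa$ tends to $\frac23$. We can therefore arrange that the function $f$ in (\ref{power}) lies in $L^p$ for some $p>3$. By Lemma \ref{sub}, $\nabla u$ is bounded.

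We may now use the results of \cite{DG} on non-collapsed RCD spaces. The Bishop--Gromov inequality holds, volume is continuous under Gromov--Hausdorff convergence, and tangent cones are metric cones. Moreover, the volume density at a point is at most $1$, and it equals $1$ exactly when the tangent cones there are Euclidean.

\smallskip
{\em Step 2: every point has density $1$, and $\rho^2|\Rm|\to0$ as $\rho\to0$.} Let $Z$ be a tangent cone at $x\in S$. Rescaling the flat coordinates of $g_0$, we identify $Z$ with $\RR^4$ by a bi-Lipschitz map, under which $S$ blows up to a line $\ell$ through the vertex.

Away from $\ell$, the space $Z$ is locally a non-collapsed limit of smooth Einstein $4$-manifolds whose Einstein constants tend to $0$. These have local $L^2$ curvature bounds, by Cheeger--Naber \cite{CN}. Hence $Z\setminus\ell$ is a Ricci-flat orbifold with isolated singularities \cite{A89,BKN}. Since it is also a topological manifold, the orbifold groups are trivial, and $Z\setminus\ell$ is smooth. But a $4$-dimensional Ricci-flat cone is flat wherever it is smooth, because its link is a $3$-dimensional Einstein manifold there. Thus $Z\setminus\ell$ is flat.

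Since $Z\setminus\ell$ is simply connected, it has a developing map, which is a local isometry to $\RR^4$. This extends to a Lipschitz map $D:Z\to\RR^4$. By ($*$), $D$ is a homeomorphism near the vertex. Its local inverse preserves volume, and is $1$-Lipschitz because generic segments miss $D(\ell)$. Small balls about the vertex therefore have at least Euclidean volume, and the density at $x$ is $1$.

If $x_j\to x$ and $R_j\to0$, the Bishop--Gromov inequality now shows that the volume ratios of the balls $B(x_j,R_j)$ tend to $1$. For $x_j\notin S$, take $R_j$ to be a small fixed multiple of $\rho(x_j)$. These balls are smooth and Einstein, so Anderson's regularity theorem \cite{A90} gives $\rho(x_j)^2|\Rm(x_j)|\to0$.

\smallskip
{\em Step 3: $\Rm$ is bounded.} Let $T$ be either half $W_\pm$ of the Weyl tensor. On an Einstein $4$-manifold, $|\nabla|T||^2\leq\frac35|\nabla T|^2$ and $|\nabla^*\nabla T|\leq C(1+|T|)|T|$; see \cite{GL}. Thus (\ref{kato}) holds with $\kappa=\frac35$ and $V=C(1+|T|)$. By Step 2, $\rho^2V\to0$, and
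$$f=(1+|T|^2)^{1/6}\leq C\rho^{-2/3}\in L^4.$$
The first part of Lemma \ref{sub} shows that $V\in L^3$. The second part then shows that $T$ is bounded.

\smallskip
{\em Step 4: harmonic coordinates.} Fix $x\in S$ and $\delta>0$, and rescale $g$ by a large constant. Since the tangent cones at $x$ are Euclidean, the unit ball about $x$ then carries a harmonic splitting map \cite{BPS}. This consists of harmonic functions $u^1,\dots,u^4$ with $|\nabla u^a|\leq C$, such that the mean of $|\langle\nabla u^a,\nabla u^b\rangle-\delta^{ab}|$ is at most $\delta$. All constants in this step are independent of $\delta$ and of the rescaling.

Let $T=\nabla^2u^a$. Interior estimates give $|T|\leq C/\rho$ on the ball of radius $\frac34$. Because $g$ is Einstein and $u^a$ is harmonic, $|\nabla^*\nabla T|\leq C|\Rm||T|$. Moreover, $\nabla T$ differs from a totally symmetric trace-free tensor by a term of size $C|\Rm||\nabla u^a|$, which is bounded by Step 3. The refined Kato inequality for trace-free Codazzi tensors \cite{SSY} is a pointwise algebraic statement, and so gives
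$$\big|\nabla|T|\big|\leq\sqrt{2/3}\;|\nabla T|+C.$$
Hence (\ref{kato}) holds with $\kappa=\frac34$ and $V$ constant, and $f=(1+|T|^2)^{1/3}\leq C\rho^{-2/3}$. By Lemma \ref{sub} and Moser's estimate, $|T|\leq C$ on the ball of radius $\frac12$.

The functions $\langle\nabla u^a,\nabla u^b\rangle$ are thus uniformly Lipschitz on a ball of fixed radius about $x$. For small $\delta$, they are therefore uniformly close to $\delta^{ab}$ there. By ($*$), the map $u=(u^1,\dots,u^4)$ is a bi-Lipschitz chart near $x$. In this chart the coefficients $g_{ab}$ are Lipschitz, and off $u(S)$ they satisfy the Einstein equation in harmonic coordinates,
$$\tfrac12\Delta g_{ab}+{\mathcal Q}_{ab}(g,\partial g)=\lambda g_{ab},$$
where $\mathcal Q$ is quadratic in $\partial g$. The rectifiable curve $u(S)$ has zero capacity, so this equation holds weakly across it. Elliptic regularity now shows that the $g_{ab}$ are smooth. The transition maps among these charts and the original charts of $M\setminus S$ are isometries between smooth metrics, and hence are smooth.
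\end{proof}

Theorem \ref{C} follows at once from Lemma \ref{einstein} and Theorem \ref{remove}. Since $y^2=32\pi^2c_1^2(X)$ in case (a), the inequality of Theorem \ref{B} is Lemma \ref{ineq}. Its equality case also follows from Lemma \ref{einstein} and Theorem \ref{remove}, since equality with $y=0$ just means that $s\geq0$. We can now finish by the argument of \cite{L09}.

\begin{proof}[Proof of Theorem \ref{A}]
Suppose that $M=X\#k\overline{\CP}_2$ is not rational or ruled. Since $s_-=0$, Theorem \ref{B} forces $c_1^2(X)=0$. By Lemma \ref{einstein} and Theorem \ref{remove}, $g$ extends to a smooth Ricci-flat metric on a smooth manifold $M'$ with the same underlying topological space as $M$. Its Euler characteristic and signature satisfy
$$(2\chi+3\tau)(M')=c_1^2(M)=-k.$$
The Hitchin--Thorpe inequality \cite{Hit} says that the left-hand side is non-negative. Hence $k=0$ and equality holds. Moreover, $b_+(M')=b_+(M)\neq0$. By \cite[Lemmas 4 and 5]{L09}, a compact Einstein $4$-manifold with $2\chi+3\tau=0$ and $b_+\neq0$ is Ricci-flat K\"ahler, and is a $K3$, Enriques, Abelian or hyper-elliptic surface.
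\end{proof}

The codimension in these results cannot be lowered. A $K3$ surface is a double cover of $\CP_2$ branched along a sextic curve, and the pull-back of the Fubini--Study metric has positive scalar curvature, with cone angle $4\pi$ along the ramification curve. After a radial change of coordinates, this metric is uniformly equivalent to a smooth one.

Two questions are left open. First, the manifold $M'$ above is bi-Lipschitz homeomorphic to $M$, by a map that is a diffeomorphism off $S$, but we have not shown that the two are diffeomorphic. Second, we have not proved Schoen's conjecture for arbitrary $4$-manifolds. For oriented $M$, Theorem \ref{remove} and the proof of Lemma \ref{einstein} reduce it to a single statement: if $M$ has a singular metric with $\inf s>0$, then it has a smooth one. By Lemma \ref{cut}, this would follow if positive scalar curvature on $N$, with stable minimal boundary, implied its existence on $M=N\cup B$ whenever $B$ lies in a tubular neighborhood of a union of circles.

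\end{document}
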